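# Maximal Matching in Dynamic Streams in $O(\log\log n)$ Passes

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the maximal matching problem in dynamic graph streams, where edges are both inserted and deleted and the space is near linear in the number of vertices. Without deletions, one greedy pass solves the problem. With deletions, the best bound known to us is $O(\log n/\log\log n)$ passes, although a constant factor approximation of the maximum matching is known to take $\Theta(\log\log n)$ passes.

We give a randomized algorithm that finds a maximal matching in $O(\log\log n)$ passes, which is optimal. With space $\tilde O(n^{1+\delta})$ it makes $O(1+\log\frac1\delta)$ passes, improving on $O(\frac1\delta)$. The algorithm runs many iterations of a multiplicative update on vertex weights in two passes, and pipelines several copies of this procedure.

## 1 Introduction

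A maximal matching is among the most widely used subroutines in graph streaming. It gives a 2 approximation for both maximum matching and minimum vertex cover, and in a stream of insertions it is found in one pass [14]. It also carries a certificate: its endpoints meet every edge. Ahn and Guha [2] built their linear programming approach to semi-streaming matching on this property. They store only weights on the vertices and update them multiplicatively, using maximal matchings among the violated edges as an oracle. They save passes by carrying out several iterations of the update in each pass.

The greedy algorithm breaks down when edges can be deleted. In such *dynamic* streams, one pass with $\tilde O(n)$ bits does not give even a constant factor approximation [9, 17]. (Throughout, $n$ and $m$ are the numbers of vertices and edges, and $\tilde O$ hides powers of $\log n$.) The standard remedy is the filtering method of Lattanzi, Moseley, Suri and Vassilvitskii [18], adapted to dynamic streams by Ahn, Guha and McGregor [4]. It finds a maximal matching in $O(\log n/\log\log n)$ passes and $\tilde O(n)$ space.

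Assadi, Behnezhad, Konrad, Naidu and Sundaresan [7] proved that $\Theta(\log\log n)$ passes are necessary and sufficient for a constant factor approximation. Their matching need not be maximal, and repeating their algorithm on the unmatched vertices only guarantees a constant factor of progress per repetition. This leaves an exponential gap: *how many passes does it take to find a maximal matching in a dynamic stream?*

**Our results:** We show that the answer is $\Theta(\log\log n)$. More generally, let $d=2m/n$ be the average degree. For any $2\le s<d$, we find a maximal matching with $\tilde O(ns)$ space in
$$O\Big(1+\log\frac{\log d}{\log s}\Big)$$
passes (Theorem 14). The algorithm runs in polynomial time and also handles parallel edges (Theorem 16). Optimality in $\tilde O(n)$ space follows from the lower bound of [7]. Table 1 gives a summary.

| Output | No. of passes | Space | Paper |
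|---|---|---|---|
| Maximal matching | $O(\log n/\log\log n)$ | $\tilde O(n)$ | [4, 18] |
| Maximal matching | $O(1/\delta)$ | $\tilde O(n^{1+\delta})$ | [4, 18] |
| $(1+\varepsilon)$ approximation, fixed $\varepsilon$ | $O(\log\log n)$ | $\tilde O(n)$ | [7] |
| $O(1)$ approximation | $\Omega(\log\log n)$ | $\tilde O(n)$ | [7] |
| Maximal matching | $O(\log\log n)$ | $\tilde O(n)$ | **here** |
| Maximal matching | $O(1+\log(1/\delta))$ | $\tilde O(n^{1+\delta})$ | **here** |

Table 1: Matchings in dynamic streams.

**Our Techniques:** We start from the idea of Ahn and Guha [2] that a pass should pay for many iterations of a multiplicative update on vertex weights. Our update divides the weight of a vertex by its load and applies a slight damping. This makes it a contraction in the maximum norm of the logarithms of the weights. As a result, *all* the iterations but the last can be run on the subgraph induced by a random set of vertices.

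The weights define a fractional matching whose nearly tight vertices, once removed, take the maximum degree from $\Delta$ to about $\sqrt\Delta$. We can round it so that all but an $\varepsilon$ fraction of these vertices are matched, at a cost of $\mathrm{poly}(1/\varepsilon)$ space per participating vertex.

The remaining exceptional vertices are the obstacle to maximality. Since they are few, we can afford a smaller $\varepsilon$ for them next time, and their number falls doubly exponentially. Clearing them before moving on to the next degree would multiply two factors of $\log\log n$. We therefore work on all degrees at once, with each level two rounds behind the one above it. A level that is ahead touches so few vertices that the levels behind can treat all of them as exceptions. The two factors then add.

**Other Related Work:** The closest upper bound is that of Behnezhad, Hajiaghayi and Harris [11], who find a maximal matching in $O(\log\log n)$ rounds of massively parallel computation. They use many machines with memory $O(n)$ each, so their total space is not $\tilde O(n)$.

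Several ingredients come from earlier work:

- Simulating many steps of a matching process on random induced subgraphs originates in [13]; see also [15].
- Our update is a one-sided form of the scaling iteration for unbalanced optimal transport, whose contraction property is due to Chizat, Peyré, Schmitzer and Vialard [12]. It is also related to proportional allocation [1].
- Rounding fractional matchings through edge colorings appears in [20].
- Giving more memory to fewer vertices is familiar from parallel connectivity [6].

Ahn and Guha develop the reuse of one sample for several iterations further in [3]. For maximal independent set, $\Theta(\log\log n)$ passes is already known to be the answer [5, 10]. That algorithm does not apply here, since the line graph has $m$ vertices. For insertion-only streams, the greedy ratio was recently shown to be optimal in one pass [8].

**Roadmap:** Section 2 describes the model and the update. Section 3 gives a three pass procedure that reduces the degree outside a small exceptional set. Section 4 pipelines this procedure to obtain a maximal matching. Section 5 replaces the maximum degree by the average degree. Section 6 covers parallel edges and a distributed version.

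## 2 The Model and the Multiplicative Update

### 2.1 Basic Tools

The stream is a sequence of insertions and deletions of edges on the vertex set $V=[n]$, and the input graph $G$ is what remains at the end. Until Section 6, $G$ is simple. We write $\Delta(H)$ for the maximum degree of a graph $H$, $\Gamma(v)$ for the neighbors of $v$ in the graph under discussion, and $V(M)$ for the endpoints of a matching $M$. We set $L=\ln n$, assume that $n$ is large, and write $\|\cdot\|$ for the maximum norm.

A subgraph of $G$ is **filtered** if we can decide from memory whether a given pair of vertices would belong to it. We obtain a stream for such a subgraph by ignoring all other updates. We use three standard facts.

**Fact 1** (Chernoff bound). *Let $Y$ be a sum of independent random variables in $[0,1]$, let $\mu\ge \mathbb EY$ and let $0<\delta\le1$. Then $\Pr[|Y-\mathbb EY|>\delta\mu]\le 2e^{-\delta^2\mu/3}$.*

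**Fact 2** (Sparse recovery). *A filtered subgraph with at most $k$ edges can be recovered deterministically in one pass, using $O(k\log n)$ bits and polynomial time.*

For this we keep $2k$ power sums of the edge identifiers modulo a large prime, and apply Reed–Solomon syndrome decoding.

**Fact 3** (Vizing's theorem; see [19]). *The edges of a simple graph $Q$ can be partitioned into $\Delta(Q)+1$ matchings in polynomial time and near linear space.*

### 2.2 The Update

Fix a graph $H$ on $V$, a number $D\ge1$ and an accuracy $1/n\le\varepsilon\le1/8$. Let $\gamma=\varepsilon/L$ and $\ln^+a=\ln\max\{1,a\}$.

**Definition 1.** *For $z\in[0,\infty)^V$, the **value** of an edge $uv$ of $H$ is $x_{uv}(z)=e^{-z_u-z_v}/D$. The **load** $\ell_v(z)$ of a vertex $v$ is the total value of its edges. Define*
$$\sigma_v(z)=\frac1D\sum_{u\in \Gamma(v)}e^{-z_u},\qquad \Phi(z)_v=\frac{\ln^+\sigma_v(z)}{1+\gamma}.$$

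Note that $\ell_v(z)=e^{-z_v}\sigma_v(z)$. In terms of the weights $y_v=e^{-z_v}$, the map $\Phi$ is the multiplicative update
$$y_v\leftarrow\min\big\{1,(y_v/\ell_v)^{1/(1+\gamma)}\big\}.$$
The edge values are never stored.

**Lemma 4.** *We have $\|\Phi(z)-\Phi(z')\|\le\|z-z'\|/(1+\gamma)$. The map $\Phi$ has a unique fixed point $z^*$, and $\|z^*\|\le L$. Every vertex has $\ell_v(z^*)\le e^\varepsilon$, and $\ell_v(z^*)\ge1$ whenever $z^*_v>0$.*

*Proof.* If $\|z-z'\|=\delta$, then $e^{-\delta}\sigma_v(z')\le\sigma_v(z)\le e^\delta\sigma_v(z')$. So $\ln^+\sigma_v(z)$ and $\ln^+\sigma_v(z')$ differ by at most $\delta$. This proves the contraction, and Banach's theorem gives the fixed point. Since $\sigma_v\le n$, we have $z_v^*\le L$.

If $z^*_v=0$, then $\ell_v(z^*)=\sigma_v(z^*)\le1$. Otherwise $\sigma_v(z^*)=e^{(1+\gamma)z_v^*}$, and so $\ell_v(z^*)=e^{\gamma z^*_v}\in[1,e^\varepsilon]$. □

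The next lemma is an approximate form of complementary slackness, and it is all that we need from the fixed point.

**Lemma 5.** *Suppose that every edge of $H$ meets a set $X$ with $|X|\le N$. Let $z\ge0$ satisfy $\|z-z^*\|\le\varepsilon$, and let $U=\{v:z_v>\varepsilon\}$. Then:*

*(a) $\ell_v(z)\le e^{3\varepsilon}$ for every $v$, and $\ell_v(z)\ge e^{-2\varepsilon}$ for $v\in U$;*

*(b) $\Delta(H-U)\le2D$;*

*(c) $|U|\le4N$.*

*Proof.* Each $x_{uv}(z)$ is within a factor $e^{2\varepsilon}$ of $x_{uv}(z^*)$, and $z^*_v>0$ for $v\in U$. So (a) follows from Lemma 4.

An edge of $H-U$ has value at least $e^{-2\varepsilon}/D$. By (a), a vertex is in at most $e^{5\varepsilon}D\le2D$ such edges. This proves (b).

Every edge meets $X$, so the total value of the edges is at most $e^{3\varepsilon}N$. Hence $e^{-2\varepsilon}|U|\le\sum_v\ell_v(z)\le2e^{3\varepsilon}N$, which gives (c). □

## 3 Warming Up: Reducing the Degree in Three Passes

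In this section $H$ is a filtered subgraph with
$$\Delta(H)\le aD^2\qquad(a\ge1),$$
and every edge of $H$ meets a set $X$ with $|X|\le N$. We find a matching that brings the maximum degree down to $2D$ outside a set of $O(\varepsilon N)$ vertices. The parameters are
$$\eta=\frac{\varepsilon\gamma}{7},\qquad \kappa=\frac{30L}{\eta^2}=O\Big(\frac{L^3}{\varepsilon^4}\Big),\qquad \rho=\frac{60L}{\varepsilon^2}\le\kappa .$$
Let $K$ be the least integer with $L(1+\gamma)^{-K}\le\varepsilon/7$. For $S\subseteq V$, define the sampled update by
$$\sigma^S_v(z)=\frac1\kappa\sum_{u\in\Gamma(v)\cap S}e^{-z_u},\qquad\Phi^S(z)_v=\frac{\ln^+\sigma_v^S(z)}{1+\gamma}.$$
It is defined at every vertex $v$, but it depends only on the coordinates of $z$ in $S$.

---

**Algorithm 1** Degree reduction. The output is a matching $M$ and an exceptional set $B$.

1. If $D\le\kappa$, recover $H$, return a maximal matching of it with $B=\emptyset$, and stop.
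2. Put each vertex in $S$ independently with probability $q=\kappa/D$.
3. **(Pass 1)** Recover $H[S]$. Starting from $w^0=0$, compute the coordinates in $S$ of $w^{i+1}=\Phi^S(w^i)$ for $i=0,\dots,K-1$.
4. **(Pass 2)** Compute $\sigma^S_v(w^K)$ for every $v\in V$, using one counter per vertex. Let $z=\Phi^S(w^K)$ and $U=\{v:z_v>\varepsilon\}$.
5. **(Pass 3)** Recover a subgraph $Q$ that contains each edge $uv$ of $H$ with probability $\rho\,x_{uv}(z)$.
6. Partition $Q$ into $\Delta(Q)+1$ matchings. Let $M$ be one that covers the most vertices of $U$. Return $M$ and $B=U\setminus V(M)$.

---

Each application of $\Phi^S$ is computed as a nonnegative vector with error at most $\eta$ per coordinate. Since $\varepsilon\ge1/n$, numbers with $O(\log n)$ bits suffice. In line 4, an insertion or deletion of $uv$ with $u\in S$ adds or subtracts the same rounded value of $e^{-w^K_u}$ at the counter of $v$.

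Line 5 is reached only if $D>\kappa\ge\rho$, so its probabilities are at most 1. We sample using a fresh random polynomial of degree less than $n$ over a prime field of size between $n^2$ and $2n^2$. This takes $O(n\log n)$ bits, makes $Q$ a filtered subgraph, and realizes each probability up to an error of $1/n$. The choices for the edges at any one vertex are mutually independent.

### 3.1 Many Iterations in Two Passes

**Lemma 6.** *With probability $1-O(n^{-9})$, the graph $H[S]$ has at most $4a\kappa^2N+120aL\kappa D$ edges.*

*Proof.* Apply Fact 1 with $\delta=1$. With $\mu=qN+30L$ we get $|X\cap S|\le2(qN+30L)$. With $\mu=qaD^2=a\kappa D\ge30L$ we get that a given vertex has at most $2a\kappa D$ neighbors in $S$. Each of these $n+1$ bounds fails with probability at most $2n^{-10}$. Every edge of $H[S]$ meets $X\cap S$, so the product of the two bounds gives the lemma. □

The iterates depend on $S$, so we cannot apply a concentration bound to them directly. We apply it only at $z^*$, which does not depend on $S$, and then use the contraction.

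**Lemma 7.** (Stability.) *With probability $1-O(n^{-9})$, every $v\in V$ satisfies*
$$|\sigma_v^S(z^*)-\sigma_v(z^*)|\le\eta\max\{1,\sigma_v(z^*)\}.\tag{1}$$
*In that case $\|w^K-z^*\|\le\varepsilon$ and $\|z-z^*\|\le\varepsilon$.*

*Proof.* The variable $\kappa\sigma_v^S(z^*)$ is a sum of independent terms in $[0,1]$, with mean $qD\sigma_v(z^*)=\kappa\sigma_v(z^*)$. Apply Fact 1 with $\mu=\kappa\max\{1,\sigma_v(z^*)\}$ and $\delta=\eta$. Then (1) fails at $v$ with probability at most $2e^{-\eta^2\kappa/3}=2n^{-10}$.

Suppose that (1) holds at every vertex. The ratio of $\max\{1,\sigma^S_v(z^*)\}$ to $\max\{1,\sigma_v(z^*)\}$ lies in $[1-\eta,1+\eta]$. Therefore
$$\|\Phi^S(z^*)-z^*\|=\|\Phi^S(z^*)-\Phi(z^*)\|\le2\eta .$$
The proof of Lemma 4 shows that $\Phi^S$ also contracts by the factor $1/(1+\gamma)$.

For the analysis, define the coordinates of $w^1,\dots,w^K$ outside $S$ by the exact update; they affect nothing that is computed. Write $w^{K+1}=z$. Including the rounding error, we have
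$$\|w^{i+1}-z^*\|\le\eta+\|\Phi^S(w^i)-\Phi^S(z^*)\|+2\eta\le\frac{\|w^i-z^*\|}{1+\gamma}+3\eta .$$
Since $\|w^0-z^*\|\le L$, for $i\in\{K,K+1\}$ we obtain
$$\|w^i-z^*\|\le L(1+\gamma)^{-i}+\frac{3\eta(1+\gamma)}{\gamma}\le\frac\varepsilon7+\frac{6\varepsilon}7=\varepsilon .\qquad\square$$

### 3.2 Rounding the Fractional Solution

**Lemma 8.** *Suppose that $\|z-z^*\|\le\varepsilon$. With probability $1-O(n^{-9})$, the graph $Q$ has at most $2\rho N$ edges, $|B|\le44\varepsilon N$, and $\Delta(H-V(M)-B)\le2D$.*

*Proof.* The expected degree of $v$ in $Q$ is within $1\le\varepsilon\rho$ of $\rho\ell_v(z)$. By Lemma 5(a) it is at most $2\rho$. Apply Fact 1 with $\mu=2\rho$ and $\delta=\varepsilon/2$. Except with probability $2n^{-10}$, the degree of $v$ is within $2\varepsilon\rho$ of $\rho\ell_v(z)$. Assume that this holds for all $v$.

Since $e^{3\varepsilon}\le1+4\varepsilon$ and $e^{-2\varepsilon}\ge1-2\varepsilon$, Lemma 5(a) gives
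$$\Delta(Q)\le(1+6\varepsilon)\rho,\qquad \deg_Q(v)\ge(1-4\varepsilon)\rho\quad\text{for }v\in U .$$
Every edge meets $X$, so $Q$ has at most $2\rho N$ edges.

Line 6 forms at most $(1+7\varepsilon)\rho$ matchings. A vertex $v\in U$ is covered by $\deg_Q(v)$ of them, which is a fraction at least $(1-4\varepsilon)/(1+7\varepsilon)\ge1-11\varepsilon$. By averaging and Lemma 5(c), the best matching misses at most $11\varepsilon|U|\le44\varepsilon N$ vertices of $U$.

Finally $U\subseteq V(M)\cup B$, so the degree bound follows from Lemma 5(b). □

**Theorem 9.** *Algorithm 1 uses at most three passes, polynomial time, and*
$$\tilde O\big(n+a\varepsilon^{-8}N+a\varepsilon^{-4}D\big)$$
*bits. With probability $1-O(n^{-9})$ it returns a matching $M$ of $H$ and a set $B$ such that $|B|\le44\varepsilon N$ and $\Delta(H-V(M)-B)\le2D$.*

*Proof.* If $D\le\kappa$, then $H$ has at most $aD^2N\le a\kappa^2N$ edges, and $H-V(M)$ has none. Otherwise apply Lemmas 6, 7 and 8, and use the edge bounds in Lemmas 6 and 8 as the capacities in Fact 2. Only one iterate $w^i$ needs to be kept at a time, and $K$ is polynomial in $n$. □

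## 4 Pipelining the Degree Reductions

We now remove the exceptional sets. Let $2^{112}\le s\le n$, and suppose that we know a number $\Delta$ with $s<\Delta\le2n$ and $\Delta(G)\le\Delta$. We have not optimized the constant. Define
$$\Lambda=\frac{\ln\Delta}{\ln s},\qquad J=\lceil\log_2\Lambda\rceil,\qquad R=\lceil\log_{17/16}\Lambda\rceil,\qquad T=R+2(J-1).$$
We use two sequences, one for degrees and one for set sizes:
$$D_j=\Delta^{2^{-j}},\qquad\qquad \nu_r=s^{-(17/16)^r},\quad N_r=ns\,\nu_r .$$
Thus $D_0=\Delta$, $D_{j-1}=D_j^2$ and $D_J\le s$. Also $N_0=n$ and $N_R\le ns/\Delta$. Since $\nu_r\le2^{-112}$, we have
$$N_{r+1}=\nu_r^{1/16}N_r\le N_r/128.\tag{2}$$

The algorithm proceeds in rounds $t=0,\dots,T-1$. Let $G_t$ be the subgraph of $G$ induced by the vertices that are unmatched at the start of round $t$. Each level $j\in\{1,\dots,J\}$ keeps an exceptional set $X_j$, and $X_0=\emptyset$ throughout. The sets $X_j$ need not be nested.

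**Definition 2.** *The **age** of level $j$ at time $t$ is $r=t-2(j-1)$. The level is **active** if $r\ge0$. The state at time $t$ is **valid** if every active level $j$, of age $r$, satisfies*

- **(Degree)** $\ \Delta(G_t-X_j)\le2rD_j$;
- **(Size)** $\ |X_j|\le N_r$.

---

**Algorithm 2** Maximal matching.

1. Start with the empty matching, $X_0=\emptyset$, and $X_1=\dots=X_J=V$.
2. **For** $t=0,\dots,T-1$:
   1. For each active level $j$, let $H_j$ consist of the edges of $G_t-X_{j-1}$ that meet $X_j$.
   2. In the same three passes, run Algorithm 1 on every $H_j$, with
      $$X=X_j,\quad N=N_r,\quad D=D_j,\quad a=2T,\quad \varepsilon=\nu_r^{1/8},$$
      where $r$ is the age of level $j$. Call the output $(M_j,B_j)$. If $N_r<1$, set $M_j=B_j=\emptyset$ instead.
   3. Scan the edges of $M_1,M_2,\dots$ in this order, and accept each edge that is disjoint from those already accepted. Add the set $M$ of accepted edges to the matching.
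   4. Simultaneously for all active levels $j$, replace $X_j$ by
      $$X_j'=X_{j-1}\cup B_j\cup\big(V(M_j)\setminus V(M)\big).$$
3. In one more pass, recover $G_T$. Add a maximal matching of $G_T$ and return the result.

---

Suppose that the state at time $t$ is valid. We first check that the calls to Algorithm 1 meet its requirements.

If level $j\ge2$ is active, then so is level $j-1$, and its age is at most $T$. Hence $\Delta(H_j)\le2TD_{j-1}=aD_j^2$. The same bound holds for $j=1$, because $\Delta(G_t)\le D_0$. The set $X_j$ meets every edge of $H_j$ and has size at most $N_r$.

If $N_r\ge1$, then $1/(ns)\le\nu_r\le2^{-112}$, so $1/n\le\varepsilon\le1/8$. If $N_r<1$, then $X_j$ is empty and $H_j$ has no edges, so the empty output satisfies the conclusion of Theorem 9.

In the next two lemmas we assume that the state at time $t$ is valid and that all calls in round $t$ succeed. We fix an active level $j$ of age $r$.

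**Lemma 10.** (Degree.) $\ \Delta(G_{t+1}-X'_j)\le2(r+1)D_j$.

*Proof.* Consider an edge of $G_{t+1}-X_j'$. It avoids both $V(M)$ and $X_j'$, and hence it avoids $X_{j-1}$, $B_j$ and $V(M_j)$.

If it also avoids $X_j$, it belongs to $G_t-X_j$, whose maximum degree is at most $2rD_j$. Otherwise it belongs to $H_j-V(M_j)-B_j$, whose maximum degree is at most $2D_j$ by Theorem 9. Adding the two bounds proves the lemma. □

The next lemma is where the delay between the levels is used.

**Lemma 11.** (Size.) $\ |X'_j|\le N_{r+1}$.

*Proof.* By Theorem 9 and (2),
$$|B_j|\le44\,\nu_r^{1/8}N_r=44\,\nu_r^{1/16}N_{r+1}\le\tfrac{44}{128}N_{r+1}.$$

A vertex of $V(M_j)\setminus V(M)$ is an endpoint of a rejected edge of $M_j$. The other endpoint of that edge must be covered by an accepted edge of some $M_i$ with $i<j$. Distinct vertices have distinct partners in $M_j$. Moreover $|M_i|\le|X_i|$, because $X_i$ meets every edge of $H_i$. Therefore
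$$|V(M_j)\setminus V(M)|\le2\sum_{1\le i<j}|X_i| .$$

Level $i<j$ has age $r+2(j-i)$. By the Size condition and (2),
$$\sum_{1\le i<j}|X_i|\le N_{r+2}+N_{r+4}+\cdots\le\tfrac1{127}N_{r+1}.$$
This sum also bounds $|X_{j-1}|$. In total, $|X'_j|\le\big(\tfrac{44}{128}+\tfrac3{127}\big)N_{r+1}\le N_{r+1}$. □

**Theorem 12.** *With probability $1-O(n^{-8})$, Algorithm 2 returns a maximal matching of $G$. It uses $3T+1=O(1+\log\Lambda)$ passes, $\tilde O(ns)$ bits, and polynomial time.*

*Proof.* A level of age 0 has $X_j=V$, so it satisfies both conditions of Definition 2. Thus the initial state is valid, and Lemmas 10 and 11 preserve validity as long as the calls succeed. Each call uses fresh randomness. There are at most $JT\le n$ calls, so they all succeed with probability $1-O(n^{-8})$.

At time $T$, level $J$ has age $R$. At most $N_R\Delta\le ns$ edges of $G_T$ meet $X_J$. By the Degree condition, at most $nRD_J\le nsR$ edges avoid $X_J$. So line 3 recovers $G_T$ in $\tilde O(ns)$ bits.

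The edges added in each round form a matching on previously unmatched vertices. After line 3, no edge joins two unmatched vertices. The output is therefore a maximal matching.

It remains to bound the space of a call, which is made only when $N_r\ge1$. We have $a=O(\log\log n)$ and
$$\varepsilon^{-8}N_r=ns,\qquad \varepsilon^{-4}D_j=\nu_r^{-1/2}D_j\le\sqrt{ns}\cdot\sqrt{2n}\le 2ns .$$
By Theorem 9 the call uses $\tilde O(ns)$ bits. At most $J=O(\log\log n)$ calls run at the same time, and the sets $X_j$ take $O(nJ)$ bits. □

## 5 Removing the Dependency on the Maximum Degree

One step of filtering [18] replaces the maximum degree by the average degree. We give a version that uses few random bits.

**Lemma 13.** *Suppose that we know a number $\hat m>2n$ with $m\le\hat m\le2m$. In one pass and $\tilde O(n)$ bits we can find, with probability $1-O(n^{-9})$, a matching $M$ with $\Delta(G-V(M))\le2\hat m/n$.*

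*Proof.* Let $\lambda=\lceil10\log_2n\rceil$. Each vertex $v$ draws $\lambda$ independent hash functions of $O(\log n)$ bits each. Every function selects the neighbors of $v$ pairwise independently, each with the same probability $p\in[n/\hat m,2n/\hat m]$.

The total number of selections is a sum of independent variables in $[0,n]$, with mean $2\lambda pm\le4\lambda n$. Dividing by $n$ and applying Fact 1 shows that it is at most $8\lambda n$, except with probability $2n^{-10}$. We recover all the selected edges.

Now process the vertices in order. If $v$ is unmatched and has selected an unmatched neighbor, match it to one such neighbor. The state at the start of $v$'s turn depends only on the hash functions of earlier vertices.

Suppose that $v$ then has $k\ge2\hat m/n$ unmatched neighbors. By Chebyshev's inequality, each of its functions misses all of them with probability at most $1/(kp)\le1/2$. So $v$ remains unmatched with probability at most $2^{-\lambda}\le n^{-10}$. The number of unmatched neighbors of a vertex never increases, and a union bound completes the proof. □

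**Theorem 14.** *For every $s\ge2$ there is a polynomial time algorithm that uses $\tilde O(ns)$ bits and, with probability at least $1-1/n$, finds a maximal matching of a dynamic stream with average degree $d$. It makes $O(1)$ passes if $d\le s$, and $O\big(1+\log\frac{\log d}{\log s}\big)$ passes otherwise. In particular:*

- *$O(\log\log n)$ passes suffice with $\tilde O(n)$ bits;*
- *$O(1+\log\frac1\delta)$ passes suffice with $\tilde O(n^{1+\delta})$ bits, for $0<\delta\le1$.*

*Proof.* We may assume that $s\ge2^{112}$, since raising $s$ to this value changes the space by a constant factor. The first pass counts the edges and sets $\hat m=m$. If $\hat m\le ns$, we recover the whole graph.

Otherwise $s<n$. We apply Lemma 13 and then run Algorithm 2 on the unmatched vertices, with $\Delta=2\hat m/n$. Since $s<\Delta\le2d\le 2n$, Theorem 12 gives the stated bounds. □

## 6 Extensions: Parallel Edges and the Blackboard Model

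### 6.1 Parallel Edges

Dynamic streams are sometimes defined so that each pair ends with a nonnegative multiplicity of at most $\mathrm{poly}(n)$. We then let $G$ be the simple graph of the pairs with positive multiplicity. Fact 2 still holds. The only steps affected are the two that use counters, namely the count of $m$ and line 4 of Algorithm 1. For these we use the following result, with its success probability amplified by taking medians.

**Fact 15** (Kane, Nelson and Woodruff [16]). *Consider a vector of dimension $\mathrm{poly}(n)$, with integer entries bounded by $\mathrm{poly}(n)$, given by a stream of updates. The number of its nonzero coordinates can be estimated within a factor $1\pm\beta$, with probability $1-n^{-10}$, in one pass and $\tilde O(\beta^{-2})$ bits.*

This also estimates sums of weights over distinct neighbors. Round each weight $e^{-w_u^K}$ to $b_u/n^6$ for an integer $b_u$. In the vector for $v$, represent each edge $uv$ with $u\in S$ by $b_u$ separate coordinates. The rounding changes $\sigma_v^S(w^K)$ by at most $n^{-5}$. We cannot afford an accurate estimate at all $n$ vertices, but few vertices need one.

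**Theorem 16.** *Theorem 14 holds for streams with parallel edges.*

*Proof.* Fact 15 gives a number $\hat m\in[m,2m]$, which is all that Section 5 uses. We replace line 4 of Algorithm 1 by two passes.

The first pass estimates $\sigma_v^S(w^K)$ at every vertex, with $\beta=1/4$. Call $v$ a *candidate* if its estimate is at least $1/2$. Any other vertex has $\sigma_v^S(w^K)<1$, so we correctly set $z_v=0$.

A candidate has $\sigma^S_v(w^K)\ge0.39$. By Lemma 7, $\sigma^S_v(z^*)\ge0.39e^{-\varepsilon}\ge0.34$, and then (1) gives $\sigma_v(z^*)\ge1/4$. If $z^*_v=0$, then $\ell_v(z^*)=\sigma_v(z^*)\ge1/4$. Otherwise $\ell_v(z^*)\ge1$ by Lemma 4. The loads at $z^*$ sum to at most $2e^\varepsilon N\le3N$, so there are at most $12N$ candidates.

The second pass estimates $\sigma^S_v(w^K)$ at the candidates, with $\beta=\eta/4$. This determines $z_v$ to within $\eta$, as Lemma 7 requires. The two passes use $\tilde O(n+N\varepsilon^{-4})$ bits and fail with probability $O(n^{-9})$. Hence Theorem 9 holds with four passes, and the remaining proofs are unchanged. □

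The lower bound of [7] states that any algorithm that uses $\tilde O(n)$ bits and finds an $O(1)$ approximate maximum matching in a dynamic stream, with constant probability, makes $\Omega(\log\log n)$ passes. A maximal matching is a 2 approximation, so we obtain the following.

**Corollary 17.** *The randomized pass complexity of maximal matching in dynamic streams with $\tilde O(n)$ space is $\Theta(\log\log n)$.*

### 6.2 The Blackboard Model

Suppose that each vertex is a player who knows its own edges. In each round the players write simultaneously on a shared blackboard, and they have public random bits.

**Corollary 18.** *With probability at least $1-1/n$, the players can find a maximal matching in $O(\log\log n)$ rounds while writing $\tilde O(n)$ bits in total.*

*Proof.* Simulate Theorem 14 with $s=2$, using one round per pass. A pass recovers filtered subgraphs with $\tilde O(n)$ edges in total, or computes $\tilde O(1)$ sums over the neighbors of each vertex. Each selected edge is written by its smaller endpoint, and each vertex writes its own sums. All the remaining computation depends only on the blackboard and the public bits, so every player can perform it. □

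The bound is on the total communication; an individual player may write more than $\mathrm{polylog}(n)$ bits.
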